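\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\kb}{\overline k}
\newcommand{\Kb}{\overline K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Subexponential Bound on a Pencil of Curves]{A Subexponential Bound for the Number of Rational Points on a Pencil of Curves}
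\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The uniform bounds in the Mordell Conjecture grow exponentially with the
Mordell--Weil rank $\rho$. We prove the bound $\exp(O(\rho^{2/3}\log^2\rho))$
in pencils that have large monodromy and satisfy a slope inequality. Examples
are the Lefschetz pencils of plane curves of degree at least five. For each
number field and each $\rho$, the bound holds for all but finitely many fibers
of rank $\rho$, and the implied constant depends only on the pencil. Away from
finitely many multisections, and in fibers of large height, it also holds for
the algebraic points in any subgroup of rank $\rho$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A smooth projective curve of genus $g\ge2$ over a number field has finitely
many rational points by Faltings's Theorem \cite{Fal}. Mazur asked whether
the number of its points in a subgroup $\Gamma$ of the Jacobian is bounded in
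terms of $g$ and the rank $\rho$ of $\Gamma$. Building on Vojta's Method
\cite{Voj}, Dimitrov, Gao, and Habegger \cite{DGH1} proved the bound
$c^{1+\rho}$ for the fibers of large height in a pencil. Their later work
\cite{DGH2} and that of K\"uhne \cite{Kuh} extend it to all curves, with
$c=c(g)$. Yu, Yuan, and Zhou \cite{YYZ} obtained the explicit bound
\[
10^{13}g^8\min\Bigl\{1+\frac5{4\sqrt g},\,1+\frac{3\log g}g\Bigr\}^{\rho}.
\]
Each of these proofs ends by packing balls or cones in $\Gamma\otimes\RR$,
and so each bound is exponential in $\rho$. Our aim is a subexponential bound
in the setting of \cite{DGH1}.

Let $k\subset\CC$ be a number field and $S$ a smooth, geometrically
irreducible curve over $k$, with a Weil height $h$ coming from a projective
embedding. Let $\pi\colon\cC\to S$ be a smooth projective family of
geometrically irreducible curves of genus $g\ge2$. Let $C$ be its generic
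fiber over $K=\kb(S)$, and $J=\Jac(C)$. We write $\omega^2$ for the
self-intersection of Zhang's admissible dualizing sheaf of $C$ \cite{Zh1}, and
$\varphi\ge0$ for the sum of his local $\varphi$-invariants \cite{Zh2}. Both
are computed over a finite extension of $K$ where $C$ is semistable, and then
divided by its degree. We assume throughout:
\begin{itemize}
\item[\texttt{(H1)}] The monodromy of the family on $H_1(\cC_s(\CC),\RR)$ is
Zariski dense in $\mathrm{Sp}_{2g}$.
\item[\texttt{(H2)}] We have $\varphi<c_g\omega^2$, where
$c_g=(2g+1)(g-1)/(2g^2)$.
\end{itemize}
For comparison, every pencil satisfies
$\varphi\le(1-1/g)^{-2}c_g\omega^2$ by \cite{Zh2}. If the degenerate fibers
are irreducible with one node and the total space is smooth, then
\texttt{(H2)} holds once the slope is at least $4$; see \S\ref{sec:ex}. Put
\[
b(\rho)=(\rho+2)^{2/3}\log^2(\rho+2).
\]

\begin{theorem}\label{thm:main}
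Assume \texttt{(H1)} and \texttt{(H2)}. There is a constant $c\ge1$, depending
only on the pencil, such that the following holds for every integer
$\rho\ge0$. Below, $\cC_s$ is embedded in its Jacobian using any
$\kb$-point, and $\Gamma$ is any subgroup of $\Jac(\cC_s)(\kb)$ of rank at
most $\rho$.
\begin{enumerate}
\item[(i)] There are a number $c_\rho$ and a closed subset
$\cE_\rho\subset\cC_{\kb}$, finite over $S$, such that
\[
\#\bigl((\cC_s\setminus\cE_\rho)(\kb)\cap\Gamma\bigr)\le c^{\,b(\rho)}
\quad\text{for all $s\in S(\kb)$ with $h(s)\ge c_\rho$.}
\]
\item[(ii)] For each finite extension $L/k$ there is a number $c_{\rho,L}$
such that
\[
\#\bigl(\cC_s(L)\cap\Gamma\bigr)\le c^{\,b(\rho)}
\quad\text{for all $s\in S(L)$ with $h(s)\ge c_{\rho,L}$.}
\]
\end{enumerate}
\end{theorem}

No points are discarded in (ii), and $c$ is independent of $L$. Taking for
$\Gamma$ the Mordell--Weil group and using Northcott's Theorem gives the next
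statement.

\begin{corollary}\label{cor:main}
Assume \texttt{(H1)} and \texttt{(H2)}, and fix $L$ and $\rho$. Among the
$s\in S(L)$ for which $\Jac(\cC_s)(L)$ has rank at most $\rho$, all but
finitely many satisfy $\#\cC_s(L)\le c^{\,b(\rho)}$.
\end{corollary}

\begin{corollary}\label{cor:plane}
The conclusions of Theorem~\ref{thm:main} and Corollary~\ref{cor:main} hold
for every Lefschetz pencil of plane curves of degree at least $5$ over a
number field.
\end{corollary}

One would like the bound $c(g,\eps)(1+\eps)^\rho$ for every $\eps>0$, every
curve, and every $\Gamma$. We do not prove this. Our height thresholds depend
on $\rho$, unlike the one in \cite{DGH1}, and they are ineffective. Removing
$\cE_\rho$ from (i) would require a subexponential bound for the
$\Kb$-points of $C$, which we do not have. Finally, \texttt{(H2)} fails for
hyperelliptic pencils.

The proof passes to a limit of counterexamples of a fixed rank. This gives
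points of $C$ over a large field. We convert the bound on the ranks in the
fibers into bounds on geometric ranks. For this we use R\'emond's form of
Vojta's Inequality \cite{Rem} and the method of Habegger's Bounded Height
Theorem \cite{Hab}, which Ge \cite{Ge} extended to families. Points that are
algebraic over $K$ are treated using \cite{CHM,Dem} and the differential
algebra of Buium \cite{Bui} and Hrushovski--Pillay \cite{HP}.

The main step concerns the remaining points. They define sections over a
complex surface, say of rank $r$. The cup square of each section is close to
a fixed space of dimension $r$. This relation involves the Ceresa cycle, and
it is of the kind Hain \cite{Hai} used for the universal curve. By the Hodge
Index Theorem it amounts to about $r^2$ quadratic conditions. We show that an
exponentially large subset of $\RR^r$ cannot satisfy so many. The tool is
Eldan's stochastic localization \cite{Eld}, in the form given in \cite{EM}.
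Barak, Kothari, and Steurer \cite{BKS} had earlier applied reweightings of
small entropy cost to quadratic systems.

\section{Vojta's Method with many points}\label{sec:vojta}

Implied constants depend only on the pencil unless we say otherwise, and $r$
is always an integer with $r\ge2$. By \texttt{(H1)} we have
$\mathrm{End}(J_{\Kb})=\ZZ$, and $J$ has no constant part. For a point $P$ of
a fiber, let $j(P)$ be the class of $(2g-2)P$ minus a canonical divisor. The
\emph{rank} of a set of points is the rank of the group generated by their
images under $j$.

Fix a sequence $s_n\in S(\kb)$ with $h(s_n)\to\infty$, and a non-principal
ultrafilter on the indices. Limits and the words ``almost all $n$'' refer to
this ultrafilter. Let $\Omega$ be the ultrapower of $\kb$. The point
$s=(s_n)\in S(\Omega)$ is generic. So $\Kb\subset\Omega$, and a sequence
$P_n\in\cC_{s_n}(\kb)$ defines a point of $C(\Omega)$. A finite subset of
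$C(\Omega)$ has \emph{fiber rank at most $r$} if its $n$-th members have rank
at most $r$ for almost all $n$. Its rank may be larger, as the relations may
vary with $n$.

For sequences of non-negative reals write $a\preccurlyeq a'$ if
$\lim a_n/a_n'<\infty$, and $a\prec a'$ if this limit is $0$. A \emph{scale}
is a sequence $\sigma\succcurlyeq h(s)$, taken up to bounded ratio. Scales
are totally ordered, and the least is $\sigma_0=h(s)$. The scale of
$P\in C(\Omega)$ is $h(s)+\hat h(j(P))$, where $\hat h$ is the N\'eron--Tate
height. Recall that $\hat h$ differs from a corresponding Weil height by
$O(h(s))$ \cite{Sil}.

The following is a special case of R\'emond's inequality \cite{Rem}; see also
\cite{Dil}.

\begin{theorem}\label{thm:remond}
Let $X\subset\mathbb P^N$ be a smooth irreducible curve over $\kb$. Let
$m\ge2$, let $x\in X^m(\kb)$, and let $\cM$ be a nef line bundle on $X^m$.
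Let $a_1,\dots,a_m,\theta,t,l$ be positive integers and $\delta\ge1$. Assume:
\begin{enumerate}
\item[(a)] The degree of $\cM$ on $X^I\times\{\mathrm{point}\}$ is at least
$\theta^{-1}\prod_{i\in I}a_i$ for each $I\subset\{1,\dots,m\}$.
\item[(b)] The bundle $\mathcal O(ta_1,\dots,ta_m)\otimes\cM^{-1}$ is
generated by sections $z_1,\dots,z_l$. After multiplication by a section of
$\cM$ that does not vanish at $x$, they are given by forms of joint height at
most $\delta\sum a_i$.
\end{enumerate}
There are $c_1$, depending only on $m,N,\deg X,\theta,t$, and $c_2$, depending
also on $l$, with the following property. If $a_i\ge c_1a_{i+1}$ for $i<m$
and $h(x_i)\ge c_2(h(X)+\delta)$ for all $i$, then
\[
\sum a_ih(x_i)\le c_1\Bigl(t\sum a_ih(x_i)-h(z(x))\Bigr).
\]
\end{theorem}

\begin{proposition}\label{prop:scales}
The points of a finite subset of $C(\Omega)$ of fiber rank at most $r$ have
at most $r^2$ scales other than $\sigma_0$.
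\end{proposition}

\begin{proof}
After a finite base change and shrinking $S$, embed $\cC$ in its Jacobian
using a $(2g-2)$-th root of the canonical class. Embed the Jacobian using a
symmetric bundle $\cL$ of class $4\Theta$, so that its fibers are
projectively normal. In this proof heights refer to $\cL$.

Suppose there are more than $r^2$ such scales, and pick one point $P_i$ of
each. Let $T$ be the largest of their N\'eron--Tate heights. Choose integers
$e_i\ge0$, depending on $n$, with $T\le4^{e_i}\hat h(P_i)<4T$. The Gram matrix
of the $2^{e_i}P_i/\sqrt T$ tends to that of non-zero vectors $u_i\in\RR^r$.

Remove from the $u_i$ a basis of their span, then a basis of the span of the
rest, and so on. As there are more than $r(r+1)/2$ vectors, two successive
bases span the same space. Keep only these $m$ vectors, ordered by increasing
scale. There is a real $\frac m2\times m$ matrix $B$ with $Bu=0$ whose columns
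split into two invertible blocks.

On the $m$-th power of a fiber, $B^*\cL^{\boxtimes m/2}$ is represented by a
semipositive form. Set the coordinates in the two blocks equal to two points
with different canonical images. There the differential of $B$ is injective,
so the form is positive. Hence its degree on each subproduct is positive.
These degrees depend continuously on $B$ and do not depend on the fiber. So
we can fix $\theta$ and $t$ such that, for all $B'$ near $B$, they are at
least $\theta^{-1}$ and $t-B'^{\top}B'$ is positive definite.

Let $B'$ be rational with denominator $q$. Put $a_i=q^24^{e_i}$, and let $\cM$
be the pull-back of $\cL^{\boxtimes m/2}$ under
$x\mapsto qB'(2^{e_i}x_i)_i$. Then (a) holds. On $J^m$ the bundle
$(qB')^*\cL^{\boxtimes m/2}$ is globally generated. So is the quotient of
$(\cL^{tq^2})^{\boxtimes m}$ by it, which is the square of an ample bundle.
Products of generators of the two are forms whose coefficients are fixed
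functions on $S$. Duplication is given by quartic forms of height $O(h(s))$
without common zero, so $[2^e]$ is given by forms of degree $4^e$ and height
$O(4^eh(s))$. Substituting these gives (b), with $l=O_{B'}(1)$ and
$\delta=O_{B'}(h(s))$.

The curve has height $O(h(s))$, and the scales are distinct and exceed
$\sigma_0$. So Theorem~\ref{thm:remond} applies for almost all $n$. Passing
to N\'eron--Tate heights costs $O_{B'}(h(s)\sum a_i)\prec T$. Dividing by
$q^2T$ and taking the limit gives $\sum|u_i|^2\le c_1|B'u|^2$. As $c_1$ is
independent of $B'$, letting $B'\to B$ gives a contradiction.
\end{proof}

\section{Two preliminary lemmas}

For a probability measure $\nu$ on a finite family of vectors, let $P,P'$ be
independent with law $\nu$. We put $y=P-\EE_\nu P$ and $y'=P'-\EE_\nu P$. The
symbol $\|\cdot\|$ denotes the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:entropy}
For all $\eps>0$ and $c_0\ge1$ there is $c$ with the following property. Let
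$V$ be a Euclidean space and $U$ a subspace of a real Hilbert space
$\mathcal H$, with $\dim V,\dim U\le r$. Let
$\cQ\colon V\otimes V\to\mathcal H$ be linear and symmetric. Assume that
$|\cQ(x,x')|\le c_0|x||x'|$, and that its restriction $\cQ_W$ to $W\otimes W$
satisfies
\begin{equation}\label{eq:HS}
\|\cQ_W^*\cQ_W\|\le c_0\dim W\qquad\text{for every subspace }W\subset V.
\end{equation}
Let $P_1,\dots,P_N$ lie in the unit ball of $V$, with $\log N\ge cr^{2/3}$.
Then there is a probability measure $\nu$ on the indices with
$\sum\nu(i)^2\le\eps$ and
\[
2\,\EE_\nu|\cQ(y,y')|^2\le\EE_\nu\dist(\cQ(P,P),U)^2+\eps.
\]
\end{lemma}

\begin{proof}
Implied constants depend only on $c_0$. Let $\iota$ be a uniformly random
index and $B_u$ an independent Brownian motion in $V$. Put
$Y_u=uP_\iota+B_u$. The law of $\iota$ given $Y$ up to time $u$ is
\[
\nu_u(i)\propto\exp\bigl(\langle Y_u,P_i\rangle-u|P_i|^2/2\bigr).
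\]
Let $x_u$, $A_u$, and $\mathcal K_u$ be the mean, the covariance, and the
fourth cumulant tensor of $P$ under $\nu_u$. The mean is a martingale with
$\EE|x_u-x_v|^2=\int_v^u\EE\tr A_w^2\,dw$; see \cite{Eld,EM}. So this integral
over $[0,\infty)$ is at most $1$. Given positive integers $n$ and $t$, one of
the first $n$ intervals of length $2t$ contributes at most $1/n$. Thus there
are times $v$ and $u$ with $v+t\le u\le2nt$ and
\begin{equation}\label{eq:times}
\EE|x_u-x_v|^2\le1/n,\qquad\EE\tr A_u^2\le1/(nt).
\end{equation}
We take $\nu=\nu_u$. The mutual information of $\iota$ and $Y_u$ is at most
$u/2$. Fano's Inequality, applied to a guess drawn from $\nu$, gives
\begin{equation}\label{eq:fano}
\EE\sum\nu(i)^2\le(nt+1)/\log N.
\end{equation}

Let $\Pi$ be the orthogonal projection onto $U+\cQ(x_v,V)$. It has rank at
most $2r$ and is determined at time $v$. Put $\cQ'=(1-\Pi)\cQ$ and
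$T'=\cQ'^*\cQ'$. Then $\|T'\|\le c_0r$ by \eqref{eq:HS}. By the definition of
the cumulant,
\begin{equation}\label{eq:cumulant}
\langle T',\mathcal K_u\rangle
=\EE_\nu|\cQ'(y,y)|^2-|\EE_\nu\cQ'(y,y)|^2-2\,\EE_\nu|\cQ'(y,y')|^2.
\end{equation}

Condition on $\iota$ and on $Y$ up to time $v$. Then $Y_u$ is a constant plus
$\sqrt{u-v}\,G$, with $G$ a standard Gaussian. As a function of $G$, the
vector $x_u$ is bounded by $1$ and has third derivative
$(u-v)^{3/2}\mathcal K_u$. Bessel's Inequality for its Hermite expansion shows
that the conditional mean of $\mathcal K_u$ has norm at most
$\sqrt6\,t^{-3/2}$. So the expectation of \eqref{eq:cumulant} is
$O(rt^{-3/2})$. Since $\cQ'(x_v,\cdot)=0$, we have
$\cQ'(y,y)=\cQ'(P,P)+O(|x_u-x_v|)$. Therefore
\begin{equation}\label{eq:mainpart}
2\,\EE\,\EE_\nu|\cQ'(y,y')|^2\le
\EE\,\EE_\nu\dist(\cQ(P,P),U)^2+O(n^{-1/2}+rt^{-3/2}).
\end{equation}

It remains to bound $\EE_\nu|\Pi\cQ(y,y')|^2=\Phi(A_u,A_u)$, where
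$\Phi(A,A')=\tr(\Pi\cQ(A\otimes A')\cQ^*)$. On positive semidefinite
operators, $0\le\Phi(A,A')\le c_0^2\tr A\tr A'$. Write $A_u=A'+A''$, where
$A''$ carries the eigenvalues larger than $1/t$. Then $\EE\tr A''\le1/n$ by
\eqref{eq:times}. The operator $tA'$ has spectrum in $[0,1]$ and trace at most
$t$. It is thus a convex combination of orthogonal projections of rank at most
$t$. If $p,p'$ are two of these and $W$ is the sum of their images, then
\[
\Phi(p,p')\le\tr(\Pi\cQ_W\cQ_W^*)\le\sqrt{2r}\cdot2c_0t.
\]
Hence $\EE\,\Phi(A_u,A_u)=O(1/n+\sqrt r/t)$.

Take $n$ large in terms of $\eps$ and $c_0$, and $t=\lceil nr^{2/3}\rceil$.
By \eqref{eq:mainpart}, the bounded random variable
$2\EE_\nu|\cQ(y,y')|^2-\EE_\nu\dist(\cQ(P,P),U)^2$ then has expectation at
most $\eps/2$. If $c$ is large, \eqref{eq:fano} makes the probability of
$\sum\nu(i)^2>\eps$ as small as we wish. Some outcome therefore has both
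properties.
\end{proof}

\begin{lemma}\label{lem:rec}
Let $\Delta\ge1$. Let $n(\kappa)\ge1$ be non-decreasing for integers
$\kappa\ge0$, with $n(0)\le\Delta$ and
$n(\kappa)\le n(\kappa-1)+\Delta\,n(\lfloor\kappa/2\rfloor)$ for $\kappa\ge1$.
Then $\log n(r)=O(\log r\cdot\log(r\Delta))$.
\end{lemma}

\begin{proof}
Summing gives $n(\kappa)\le(\kappa+1)\Delta\,n(\lfloor\kappa/2\rfloor)$. Now
iterate.
\end{proof}

\section{A pencil of curves: transcendental points of the generic fiber}

This section is purely geometric. Its goal is the following bound.

\begin{proposition}\label{prop:geom}
Let $\Sigma\subset C(\Omega)$ be finite, and assume one of the following.
\begin{enumerate}
\item[(I)] The set $\Sigma$ has rank at most $r$ and does not meet $C(\Kb)$.
\item[(II)] For some algebraically closed field $k'$ with
$\Kb\subset k'\subset\Omega$, any two points of $\Sigma$ are algebraically
independent over $k'$, and $\Sigma$ has rank at most $r$ modulo $J(k')$.
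\end{enumerate}
Then $\log\#\Sigma=O(r^{2/3}\log r)$.
\end{proposition}

\subsection{Setup on a surface}\label{sec:setup}
We may assume $\#\Sigma\ge2$. In case (I), cut the locus of the tuple $\Sigma$
over $\Kb$ down to a general curve, and normalize it. It is defined over the
function field of a finite cover $B$ of an open part of $S$, over which we may
take $C$ to be semistable. We then extend scalars to $\CC$.

In case (II) we may assume that $k'$ has finite transcendence degree, and
embed it in $\CC$ over $\kb$. Cut the locus of $\Sigma$ down to a general
surface, resolve it, and fiber it by a Lefschetz pencil with base $B$. Here
$B\to S$ is constant, and its image is a point whose Jacobian has
endomorphism ring $\ZZ$.

In both cases, after shrinking $B$, we have a smooth projective family
$Z\to B$ of connected complex curves. We also have distinct $B$-morphisms
$f_P\colon Z\to\cC_B$ of degrees $d_P\ge1$, for $P\in\Sigma$. In this section
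$\omega^2$ and $\varphi$ refer to $\cC_B\to B$. So in case (I) both are
multiplied by $\deg(B/S)$, and in case (II) both vanish. By \texttt{(H2)} we
have $\varphi=\vartheta c_g\omega^2$, with $\vartheta<1$ depending only on
the pencil.

Let $\HH$ be the local system $H_1(\cC_s(\CC),\RR)$, with polarization $E$. A
section $x$ of the Jacobian over a complex manifold has local real coordinates
in $\HH$, its Betti coordinates. Their differential is a closed $\HH$-valued
$1$-form $\beta_x$ of total Hodge type $(0,0)$. Put
\[
\eta(x,x')=E(\beta_x\wedge\beta_{x'}),\qquad F_x=\eta(x,x).
\]
Then $\eta$ is symmetric and extends to real linear combinations of sections.
In a unitary frame $\beta_x$ is a $g$-tuple of $(1,0)$-forms $w_a(x)$, and
$F_x=i\sum_aw_a(x)\wedge\overline{w_a(x)}\ge0$.

We identify $P\in\Sigma$ with $j(f_P)/(2g-2)$. Let $V$ be the real span of
these, modulo the $x$ with $\beta_x=0$. Then $\dim V\le r$. Let $F$ be the
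pull-back of a K\"ahler form of mass $1$ on the completion of $B$. A product
of two $2$-forms will mean the integral over $Z$ of their wedge product.

The form $F_x$ is the curvature of the nef adelic line bundle that defines the
N\'eron--Tate height of $x$ for $2\Theta$. The integrals converge and equal
the adelic intersection numbers over $\CC(B)$ by \cite[Theorem~B]{GV}. Put
$\deg x=F_xF$, so that $\deg P=2gd_P$. Let $\psi_P$ be the pull-back under
$f_P$ of the admissible dualizing sheaf. By \cite{Zh1},
\begin{equation}\label{eq:psi}
F_P=\frac g{g-1}\psi_P-\frac{\omega^2}{4(g-1)^2}F,\qquad
\psi_P^2=d_P\omega^2,\qquad F_P^2=\frac g{g-1}d_P\omega^2.
\end{equation}

\begin{lemma}\label{lem:degrees}
The degrees $d_P$ lie in $O(r\log r)$ intervals of the form $[d,2d]$.
\end{lemma}

\begin{proof}
Let $R$ be the function field of the geometric generic fiber of $Z\to B$. Let
$\Lambda$ be the $\mathbb Q$-span of $\Sigma$ modulo constant maps. Consider
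the $R$-vector space of additive maps $W\colon\Lambda\to R^g$, which has
dimension at most $gr$. For each $P$ impose that $W(P)$ lies on the line given
by the canonical image of $f_P$ in $\mathbb P^{g-1}(R)$. That point has height
$(2g-2)d_P$. So the condition consists of linear equations of at most this
height. The differential satisfies all these conditions and is non-zero at
every $P$.

Impose the conditions in order of increasing degree. The space of solutions
drops at the first step, and at most $gr$ times in all. Given $P$, let $d$ be
the degree at the last drop not after $P$. By Cramer's Rule the solution space
at that stage has a basis of vectors of height at most $gr(2g-2)d$. One of
them has $W(P)\ne0$, and then $W(P)$ represents the canonical image of $f_P$.
Hence $d\le d_P\le grd$.
\end{proof}

So from now on we assume that all $d_P$ lie in $[d,2d]$.

\subsection{Cup squares}

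\begin{lemma}\label{lem:hodge}
The intersection form on the span of $F$ and the $\eta(x,x')$ has exactly one
positive direction. There are a Hilbert space $\mathcal H$ and a symmetric
bilinear map $\cQ\colon V\times V\to\mathcal H$ with
\begin{equation}\label{eq:Q}
\langle\cQ(x,x),\cQ(x',x')\rangle=\eta(x,x')^2+\frac1{2g}F_xF_{x'}.
\end{equation}
There is a subspace $U\subset\mathcal H$ with $\dim U\le r$ and
$\dist(\cQ(P,P),U)^2\le d_P\varphi$ for all $P\in\Sigma$.
\end{lemma}

\begin{proof}
There is a positive direction, as $F_PF>0$. We use a flat symplectic basis of
$\HH$ and sum over repeated indices. On $\bigwedge^2\HH$ we have the pairing
$(\alpha,\alpha')=E_{ac}E_{bd}\alpha^{ab}\alpha'^{cd}$ and the trace
$\tr\alpha=E_{ab}\alpha^{ab}$. The projections to the trace zero part
$\bigwedge^2_0\HH$ satisfy
\[
(\alpha_0,\alpha_0')=(\alpha,\alpha')-\frac1{2g}\tr\alpha\,\tr\alpha'.
\]
Put $\alpha(x)^{ab}=\beta_x^a\wedge\beta_x^b$. Then
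$-\int_Z(\alpha(x)_0,\alpha(x')_0)$ is the right-hand side of \eqref{eq:Q}.
We must show that this pairing is semidefinite. The sign is then the right
one, as $F_x^2\ge0$.

\emph{Case} (II). The forms extend to a smooth projective surface, and $\HH$
is constant. If $x$ is a section, the integral of $\alpha(x)_0$ over a curve
is a rational Hodge class in $\bigwedge^2_0\HH$. It vanishes because the
endomorphism ring is $\ZZ$. So all classes $\alpha(x)_0$ are primitive, and
they have total type $(0,0)$. The Hodge--Riemann relations give the first two
claims. By \eqref{eq:psi} we have $\cQ(P,P)=0$, so we take $U=0$.

\emph{Case} (I). Let $\beta$ be the form on $\cC_B$ attached to $j/(2g-2)$,
and put $F_0=E(\beta\wedge\beta)$. Define
\[
\mu^{abc}=\pi_*(\beta^a\wedge\beta^b\wedge\beta^c),\qquad
\ell(x)^{ab}=E_{cd}\,\mu^{abc}\wedge\beta_x^d.
\]
Then $\ell(x)$ is closed and of total type $(0,0)$. By Cauchy--Schwarz on the
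fibers, the $(1,1)$-form $|\mu|^2$ on $B$ is $O(\pi_*(F_0\wedge F_0))$. So it
has finite mass.

To the restriction of a K\"ahler form on a projective completion of $Z$ add
the following: a complete metric of finite area on $B$, the form $|\mu|^2$,
and the $F_x$ for $x$ in a basis of $V$. This gives a complete K\"ahler metric
of finite volume on $Z$. All our forms are bounded for it, hence square
integrable.

On a complete K\"ahler manifold, a closed $L^2$-form with values in a
polarized variation of Hodge structure differs from its harmonic part by a
limit of differentials of compactly supported forms. So passing to harmonic
parts does not change our pairings. By the K\"ahler identities \cite{Zuc}, it
preserves the total type. Moreover, the contraction of a harmonic $2$-form
with the K\"ahler form is harmonic, hence a flat section. The pairing is
pointwise definite on primitive $2$-forms of a fixed total type.

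With trivial coefficients the flat sections form a line, and this gives the
first claim. By \texttt{(H1)}, $\bigwedge^2_0\HH$ has no flat sections. We take
for $\mathcal H$ its real harmonic $L^2$-forms of degree $2$ and total type
$(0,0)$. Let $\cQ(x,x)$ be the harmonic part of $\alpha(x)_0$, and let $U$
consist of the harmonic parts of the $\ell(x)_0$.

The forms $\alpha(P)$ and $\ell(P)$ are pull-backs under $f_P$ of forms
$\alpha$ and $\ell$ on $\cC_B$. Let $\beta_1,\beta_2$ be the pull-backs of
$\beta$ to $\cC_B\times_B\cC_B$, and put $\eta_{12}=E(\beta_1\wedge\beta_2)$.
Integrate along the fibers, using $\pi_*(\beta^a\wedge\beta^b)=E_{ab}$. We
find that $\int(\alpha,\ell)$, $\int(\ell,\ell)$, and $\int\eta_{12}^3$ all
equal
\[
\int_BE_{aa'}E_{bb'}E_{cc'}\,\mu^{abc}\wedge\mu^{a'b'c'}
\]
up to sign. In the same way, $\int\tr\alpha\wedge\tr\ell$ and
$\int\tr\ell\wedge\tr\ell$ equal
$\pm\int\eta_{12}\wedge p_1^*F_0\wedge p_2^*F_0$. The last integral is a
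multiple of the N\'eron--Tate height of the sum of $j$ over a canonical
divisor, so it is zero.

By \cite[Theorems 1.3.1 and 2.3.5]{Zh2}, the number $-\int\eta_{12}^3$ is the
height of the Gross--Schoen cycle, and it equals
$\gamma=\frac{2g+1}{2g-2}\omega^2-\varphi>0$. So the projection of $\cQ(P,P)$
to the line spanned by the harmonic part of $\ell(P)_0$ has squared length
$d_P\gamma$. By \eqref{eq:psi} and \eqref{eq:Q} we have
$|\cQ(P,P)|^2=\frac{2g+1}{2g-2}d_P\omega^2$. The difference is $d_P\varphi$.
\end{proof}

Since $F^2=0$ and $F_PF>0$, the intersection form is negative semidefinite on
$F^\perp$. For $x,x'\in V$ of positive degree put
\[
\delta(x,x')=\frac{F_xF_{x'}}{\deg x\,\deg x'}.
\]
Then $2\delta(x,x')-\delta(x,x)-\delta(x',x')$ is the square of a seminorm of
$F_x/\deg x-F_{x'}/\deg x'$. It follows that
\begin{equation}\label{eq:tri}
\delta(x,x'')\le2\delta(x,x')+2\delta(x',x'').
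\end{equation}
For distinct $P,Q\in\Sigma$ we have $\delta(P,Q)>0$. In case (I) this follows
from \eqref{eq:psi} and \eqref{eq:tri}, and in case (II) from independence.
Also $\delta(Q,Q)\le2\delta(P,P)$ by \eqref{eq:psi}. Put $M=10^5$.

\begin{lemma}\label{lem:homog}
Let $I\subset\Sigma$ and $\lambda>0$. Suppose that
$\lambda/M^7\le\delta(P,Q)\le\lambda$ for all distinct $P,Q\in I$. Then
$\log\#I=O(r^{2/3})$.
\end{lemma}

\begin{proof}
Assume $\#I\ge2$ and put $R=\lambda d^2$. By \eqref{eq:psi} and
\eqref{eq:tri}, the numbers $d\omega^2$, $F_PF_Q$, and $\psi_P\psi_Q$ are
$O(R)$ for all $P,Q\in I$. Fix distinct $P_0,Q_0\in I$ and put
$D=F_{P_0}+F_{Q_0}$, so that $D^2\gg R$. Give $V$ the Euclidean norm
$|x|^2=F_xD/(c'R)$, with $c'=O(1)$ chosen so that $I$ lies in the unit ball.

\emph{Step 1: Lemma~\ref{lem:entropy} applies to $\cQ/\sqrt R$ with
$c_0=O(1)$.} The signature in Lemma~\ref{lem:hodge} gives
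\[
0\le F_xF_{x'}\le2(F_xD)(F_{x'}D)/D^2=O(R|x|^2|x'|^2).
\]
By polarization, the tensor $T(x_1,\dots,x_4)=\eta(x_1,x_2)\eta(x_3,x_4)$ is
$O(R)$ on unit vectors.

Restrict $T$ to a subspace $W$ with orthonormal basis $(e_i)$. It is the
integral over $z\in Z$ of tensors $T_z$. Up to constants and the order of the
arguments, $T_z$ is a sum of the tensors $u_{ab}\otimes\overline{u_{ab}}$,
where $u_{ab}(x,x')=w_a(x)\wedge w_b(x')$. As $Z$ is a surface, $u_{ab}$ has
rank at most $2$ at each point. Its singular value decomposition gives
\[
|\langle T,T_z\rangle|\ll R\sum_{a,b}\|u_{ab}\|^2
\ll R\,\Bigl(\sum_iF_{e_i}\Bigr)^{\wedge2}(z).
\]
Integrating yields $\|T\|^2\ll R\sum_{i,j}F_{e_i}F_{e_j}\ll R^2(\dim W)^2$. By
\eqref{eq:Q}, $\cQ^*\cQ$ is a fixed linear combination of three permutations
of $T$. This proves both hypotheses of Lemma~\ref{lem:entropy}.

Let $0<\eps<1/2$, and suppose that $\log\#I\ge c(\eps)r^{2/3}$. We obtain a
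measure $\nu$ on $I$ with $\sum\nu(P)^2\le\eps$ and
\begin{equation}\label{eq:upper}
2\,\EE_\nu|\cQ(y,y')|^2\le\varphi\,\EE_\nu d_P+\eps R.
\end{equation}

\emph{Step 2: a lower bound.} Put $F_\nu=\EE_\nu F_y$. By \eqref{eq:Q},
\begin{align*}
2\,\EE_\nu|\cQ(y,y')|^2&=F_\nu^2+\frac{g+1}g\,\EE_\nu\eta(y,y')^2,\\
0\le|\EE_\nu\cQ(y,y)|^2&=\EE_\nu\eta(y,y')^2+\frac1{2g}F_\nu^2.
\end{align*}
Hence
\begin{equation}\label{eq:lower}
2\,\EE_\nu|\cQ(y,y')|^2\ge c_gF_\nu^2.
\end{equation}

We bound $F_\nu$ by Mumford's argument. Distinct points $p,q$ of the generic
fiber of $\cC_B$ satisfy
$\hat h(p-q)=\omega\cdot p+\omega\cdot q+2(p,q)$. The admissible pairing
$(p,q)$ is a non-negative intersection number plus the values of the Green
functions of the reduction graphs \cite{Zh1}. These Green functions are
positive semidefinite kernels. The sum of their maxima is $O(\omega^2)$, as
both quantities are proportional to $\deg(B/S)$. So their values off the
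diagonal, weighted by $\nu\otimes\nu$, add up to at least $-c''\eps\omega^2$
with $c''=O(1)$. Since $F_\nu=\frac12\EE_\nu F_{P-P'}$, the class
\[
(F_\nu+c''\eps\omega^2F)-\sum_P\nu(P)(1-\nu(P))\psi_P
\]
has non-negative height at all but finitely many points of the generic fiber
of $Z$. It therefore meets nef classes non-negatively. Both of its terms are
nef, so we may compare their squares. With $\Xi=\EE_\nu\psi_P\psi_{P'}$ this
gives
\begin{equation}\label{eq:mumford}
F_\nu^2\ge\Xi-O(\eps R).
\end{equation}

The class $\psi_P/d_P-\psi_Q/d_Q$ lies in $F^\perp$, so
$\psi_P\psi_Q\ge\frac12(d_P+d_Q)\omega^2$. Thus
$\varphi\,\EE_\nu d_P\le\vartheta c_g\Xi$. Now
\eqref{eq:upper}--\eqref{eq:mumford} give $(1-\vartheta)c_g\Xi=O(\eps R)$. But
\eqref{eq:psi} gives $\psi_P\psi_Q\ge\frac14F_PF_Q\gg R$ for $P\ne Q$, so
$\Xi\gg R$. This is a contradiction once $\eps$ is small in terms of the
pencil.
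\end{proof}

\subsection{Proof of Proposition~\ref{prop:geom}}
Let $e(P,\lambda)\le r$ be the largest dimension of a subspace of $V$ whose
non-zero elements $x$ satisfy $\deg x>0$ and $\delta(x,P)\le\lambda$. We claim
that for distinct $P,Q\in\Sigma$ and $\delta=\delta(P,Q)$,
\begin{equation}\label{eq:add}
e(P,\delta/M)+e(Q,\delta/M)\le e(P,M\delta).
\end{equation}

Let $x$ and $x'$ have degree $1$ and lie in subspaces that realize the two
terms on the left. By \eqref{eq:tri}, we have $a=F_xF_{x'}\ge\delta/5$ and
$F_x^2,F_{x'}^2\le\eps a$, where $\eps=20/M$. Write $\eta=\eta(x,x')$ and
$\theta=\eta F\in[-1,1]$. Cauchy--Schwarz in \eqref{eq:Q} gives
$\eta^2\ge-(\frac1{2g}+\frac54\eps)a$. Cauchy--Schwarz for the semipositive
form $\eta(\cdot,\cdot)F_x$ gives $|\eta F_x|\le\sqrt\eps\,a$, and likewise
for $x'$. The class $\eta-\frac\theta2(F_x+F_{x'})$ lies in $F^\perp$, so its
square is at most $0$. Expanding it gives
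\[
\theta^2\le1/g+\tfrac52\eps+4\sqrt\eps<(4/5)^2.
\]
Hence $\deg(x+x')\ge\frac15(\deg x+\deg x')$ for all $x,x'$ in the two
subspaces, and their sum is direct. From $F_{x+x'}\le2F_x+2F_{x'}$ and
\eqref{eq:tri} we get $\delta(x+x',P)\le25\delta$. This proves
\eqref{eq:add}.

For $I\subset\Sigma$ with $\#I\ge2$, let $\diam I$ be the largest value of
$\delta$ on distinct points of $I$. Put
$\kappa(I)=\max_{P\in I}e(P,M\diam I)$, which lies between $1$ and $r$. For
smaller sets put $\kappa(I)=0$.

Let $\lambda=\diam I$. If $I'\subset I$ has $\diam I'\le\lambda/M^3$, then
$\kappa(I')<\kappa(I)$. Indeed, for $P\in I'$ there is by \eqref{eq:tri} a
point $Q\in I$ with $\delta=\delta(P,Q)\ge\lambda/4$. We have
$\delta(Q,Q)\le8\lambda/M^3\le\delta/M$, so $Q\ne P$ and $e(Q,\delta/M)\ge1$.
As $M\diam I'\le\delta/M$, the assertion follows from \eqref{eq:add}.

Choose a maximal subset of $I$ on whose distinct points $\delta$ exceeds
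$\lambda/M^7$. By Lemma~\ref{lem:homog} it has at most
$\Delta=\exp(O(r^{2/3}))$ elements. It splits $I$ into at most $\Delta$ parts,
each a single point or of diameter at most $4\lambda/M^7$. Call a part $I'$
\emph{heavy} if $\kappa(I')>\kappa(I)/2$. If $P$ and $Q$ attain the maxima
that define $\kappa$ for two heavy parts, then \eqref{eq:add} forces
$\delta(P,Q)<4\lambda/M^5$. So the union of the heavy parts has diameter at
most $\lambda/M^3$, and its value of $\kappa$ is less than $\kappa(I)$.

Let $n(\kappa)$ be the largest size of a set $I$ with $\kappa(I)\le\kappa$. We
have shown that $n$ satisfies the hypothesis of Lemma~\ref{lem:rec}. Together
with Lemma~\ref{lem:degrees} this proves the proposition. \qed

\section{A pencil of curves: multisections of genus at most one}

\begin{proposition}\label{prop:low}
Let $X$ be an irreducible complex curve of geometric genus at most $1$ that
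dominates $S$. If $\Sigma\subset C(\CC(X))$ has rank at most $r$, then
$\#\Sigma\le r^{O(1)}$.
\end{proposition}

\begin{proof}
Fix non-constant functions $t$ on $S$ and $u$ on $C$, and write $'=d/dt$. We
freely discard $O(1)$ points of $\Sigma$, such as the poles of $u$.

Some fibered power $\cC^n$ over $S$ dominates a variety of general type of
positive dimension \cite[Theorem~1.3]{CHM}. On such a variety all entire
curves satisfy one non-trivial algebraic differential equation \cite{Dem}. So
for some $m$, the $m$-jets of entire curves in a projective completion of
$\cC^n$ are not Zariski dense in its jet space. Their Zariski closure is
stable under reparametrization. The jets parametrized by $t$ have a dense
orbit under reparametrization, so they do not all lie in this closure.

The smooth completion of $X$ is dominated by $\CC$. Hence there is a fixed
non-zero polynomial over $\CC(S)$ that vanishes at
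$(u(P_i)^{(l)})_{i\le n,\,l\le m}$ for all $P_1,\dots,P_n\in\Sigma$.
Substitute points of $\Sigma$ for one $P_i$ after another, for as long as the
polynomial can be kept non-zero. We end with a non-zero polynomial
$A(u_0,\dots,u_m)$ over $\CC(X)$ of degree $O(1)$ such that
$A(u,u',\dots,u^{(m)})=0$ on $\Sigma$.

Differentiate $A$ repeatedly, each time with respect to the last variable that
occurs. This splits $\Sigma$ into $O(1)$ parts. On each part some such
polynomial $A(u_0,\dots,u_l)$ vanishes and $\partial A/\partial u_l$ does not.

Let $\mathcal U$ be a differential closure of $\CC(X)$. Let
$\mu\colon J(\mathcal U)\to\mathcal U^g$ be the Manin homomorphism, whose
kernel has finite order as a differential algebraic group. For each $i$ there
is a non-zero linear differential operator $D_i$ of order at most $r$ that
kills $\mu_i(j(\Sigma))$. The equations $D_i\mu_i=0$ again define a subgroup
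of finite order. As $J$ has no constant part, Buium's Theorem
\cite[Theorem~2]{Bui} shows that it meets the curve $j(C)$ in a finite set.

Fix one part. Use as variables $u_0,\dots,u_l$, the coordinates of an affine
chart of $C$ on which $u$ is \'etale, and the inverse of
$\partial A/\partial u_l$. The conditions defining the part become a system
$z\in Y$, $z'=\xi(z)$ in $N=O(1)$ variables, with $Y$ and $\xi$ given by
polynomials of degree $O(1)$. On its solutions, $D_i\mu_i\circ j$ is a
polynomial in $z$ of degree $O(r)$. After adding these equations, the system
reads $(z,z')\in Y'$ with $Y'\subset\mathbb A^{2N}$ of degree $r^{O(1)}$, and
it has finitely many solutions. By \cite{HP}, see also \cite{FL}, such a
system has at most $(\deg Y')^{2^N}$ solutions.
\end{proof}

\section{A pencil of curves: the subexponential bound}

We return to the notation of \S\ref{sec:vojta}. For a scale $\sigma$, the
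elements of $\Omega$ of height $\preccurlyeq\sigma$ form an algebraically
closed field $\Omega_\sigma\supset\Kb$. For $\sigma>\sigma_0$, those of height
$\prec\sigma$ form another such field $\Omega_\sigma^-$, and we put
$J_\sigma^-=J(\Omega_\sigma^-)$. We set $\Omega_{\sigma_0}^-=\kb$ and
$J_{\sigma_0}^-=0$.

\subsection{From fiber rank to rank}

\begin{lemma}\label{lem:AS}
Let $x_1,\dots,x_m\in J(\Omega_\sigma)$ be linearly independent modulo
$J_\sigma^-$. Let $t$ be the rank of the matrix
$G=\lim(\langle x_i,x_j\rangle/\sigma)$ of N\'eron--Tate pairings. Let $e$ be
the transcendence degree of $(s,x)$ over $\Omega_\sigma^-$. Then
$gm\le gt+e$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Choose a finite tuple
$b$ in $\Omega_\sigma^-$ such that $(s,x)$ has transcendence degree $e$ over
$\kb(b)$. If $\sigma>\sigma_0$, include the coordinates of $s$ in $b$. Let $Z$
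be a smooth open part of the locus of $(s,x,b)$ over $\kb$. With the forms of
\S\ref{sec:setup} and the Fubini--Study form, put
\[
\Psi=b^*\omega_{\mathrm{FS}}+\sum_\lambda F_{\lambda\cdot x},
\]
where $\lambda$ runs over a basis of $\ker G\subset\RR^m$.

Suppose that $\Psi^{\wedge\dim Z}\ne0$. Then the corresponding nef adelic line
bundle is geometrically big. So on a dense open subset of $Z$, the height
$h(b)+\sum\hat h(\lambda\cdot x)$ is at least a positive multiple of an ample
height, minus a constant \cite[\S\S5.3--5.4]{YZ}. Real coefficients are
allowed here because bigness is an open condition. At our generic point the
first height is $\prec\sigma$. The second is $\succcurlyeq\sigma$, since
either $\sigma=\sigma_0$ or $x_1\notin J(\Omega_\sigma^-)$. This is a
contradiction.

So $\Psi$ has a non-zero kernel everywhere. Where its rank is constant, the
kernel defines a foliation with complex leaves. Choose a holomorphic disc in a
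leaf, through a point of $Z(\CC)$ that is generic over $\kb$. Let $Y$ be the
Zariski closure of the disc over $\CC$. On the disc, $b$ and the Betti
coordinates of all $\lambda\cdot x$ with $\lambda\in\ker G$ are constant.

Suppose first that $s$ is not constant on the disc. Then $\sigma=\sigma_0$, so
$\dim Y\le e$. Lift the disc to $\CC^{gm}\times\mathfrak H_g$, with
coordinates $(u,\tau)$. The lift satisfies equations
$\lambda\cdot u=p_\lambda+\tau q_\lambda$ with constant $p_\lambda,q_\lambda$.
So its Zariski closure has dimension at most $gt+\dim\mathfrak H_g$. By
\texttt{(H1)} and the independence of the $x_i$, it lies in no proper weakly
special subvariety. The Ax--Schanuel Theorem \cite{Gao} then says that the
dimensions of the Zariski closures of the lift and of its image add up to at
least $gm+\dim\mathfrak H_g+1$. Hence $gm<gt+e$.

Suppose now that $s$ is constant on the disc. Its value is generic, so the
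Jacobian there has endomorphism ring $\ZZ$. Let $\Lambda\subset\ZZ^m$ consist
of the $\lambda$ for which $\lambda\cdot x$ is constant on $Y$. Its rank $m'$
is less than $m$. A basis of $\Lambda$ gives a tuple $x'$ as in the lemma,
with invariants $t'$ and $e'$.

The smallest coset containing $x(Y)$ has dimension $g(m-m')$. The logarithm of
$x$ on the disc lies in a translate of
$(\Lambda_\RR+\ker G)^\perp\otimes\CC^g$, which has dimension $g(t-t')$. So
Ax's Theorem \cite{Ax} gives $g(m-m')\le g(t-t')+\dim Y$. Moreover $Y$ lies in
the fiber of $(s,x',b)$ through a generic point, so $\dim Y\le e-e'$. Adding
the inequality $gm'\le gt'+e'$ completes the induction.
\end{proof}

\begin{corollary}\label{cor:rank}
Let $\Sigma\subset C(\Omega)$ be a finite set of points of scale $\sigma$,
of fiber rank at most $r$.
\begin{enumerate}
\item[(i)] Its rank modulo $J_\sigma^-$ is at most $2r+1$.
\item[(ii)] If $\tau<\sigma$ is a scale and $\Sigma$ has transcendence degree
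$1$ over $\Omega_\tau$, then its rank modulo $J_\tau^-$ is at most $4r+1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $m$ points of $\Sigma$ that are independent modulo the group in question.
Together with $s$ they have transcendence degree at most $m+1$. In (i),
Lemma~\ref{lem:AS} gives $gm\le gr+m+1$, which suffices.

In (ii), let $\Lambda$ be the group generated by their images under $j$. Let
$m'$ be the rank of $\Lambda'=\Lambda\cap J_\sigma^-$. The points of $\Sigma$
are transcendental over $\Omega_\sigma^-$, so
$\Omega_\tau(\Sigma)\cap\Omega_\sigma^-=\Omega_\tau$. Thus
$\Lambda'\subset J(\Omega_\tau)$, and $(s,\Lambda')$ has transcendence degree
at most $m$ over $\Omega_\tau^-$. Lemma~\ref{lem:AS} at the scales $\sigma$
and $\tau$ gives $g(m-m')\le gr+1$ and $gm'\le gr+m$. Hence
$(g-1)m\le2gr+1$.
\end{proof}

\subsection{Points of one scale}

\begin{proposition}\label{prop:one}
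Let $\Sigma\subset C(\Omega)\setminus C(\Kb)$ be a finite set of points of
scale $\sigma$, of fiber rank at most $r$. Then
$\log\#\Sigma=O(r^{2/3}\log^2r)$.
\end{proposition}

\begin{proof}
Let $\Delta=\exp(O(r^{2/3}\log r))$ be the bound of
Proposition~\ref{prop:geom} for rank $4r+1$. If $\sigma=\sigma_0$, then
$\#\Sigma\le\Delta$ by Corollary~\ref{cor:rank}(i) and case (I). So assume
$\sigma>\sigma_0$.

Let $P,Q\in\Sigma$. If they are algebraically independent over
$\Omega_\sigma^-$, put $\tau(P,Q)=\sigma$. Otherwise let $\tau(P,Q)$ be the
least scale $\tau$ such that they are dependent over $\Omega_\tau$. It exists
because their locus over $\Omega_\sigma^-$ has a smallest, finitely generated,
field of definition over $\Kb$. Algebraic dependence is transitive here, so
$\tau$ satisfies the ultrametric inequality.

For $I\subset\Sigma$ let $\kappa(I)\le2r+1$ be its rank modulo $J_\sigma^-$.
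Let $\tau$ be the largest value of $\tau(P,Q)$ on $I$. By
Corollary~\ref{cor:rank}, the rank of $I$ modulo $J_\tau^-$ is at most $4r+1$.
If $\tau=\sigma_0$, then $\#I\le\Delta$ by case (I). Otherwise the relation
$\tau(P,Q)<\tau$ splits $I$ into at least two classes. Their representatives
satisfy (II) with $k'=\Omega_\tau^-$, so there are at most $\Delta$ classes.

We claim that distinct classes satisfy $\kappa(I_1)+\kappa(I_2)\le\kappa(I)$.
If not, there are $x_i\notin J_\sigma^-$ in the groups generated by the
$j(I_i)$ such that $x_1-x_2\in J_\sigma^-$. Each class has transcendence
degree $1$ over $k'$, and the two are independent. So the locus of
$(x_1,x_2)$ over $k'$ is a product of two curves $X_1\times X_2$. But $x_1$ is
transcendental over $k'(x_1-x_2)\subset\Omega_\sigma^-$, so $X_1-X_2$ has
dimension at most $1$. Then $X_1$ is a translate of an elliptic curve in $J$,
contrary to \texttt{(H1)}.

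Every class has $\kappa\ge1$. So every class has $\kappa<\kappa(I)$, and at
most one has $\kappa>\kappa(I)/2$. Lemma~\ref{lem:rec} now applies, with
$n(\kappa)$ the maximum of $\Delta$ and of all $\#I$ with
$\kappa(I)\le\kappa$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Fix $\rho$ and put $r=\rho+2$. For any choice of base point, a subset of
$\cC_s(\kb)\cap\Gamma$ has rank at most $r$. Let
$N=\lfloor c^{\,b(\rho)}\rfloor+1$.

Suppose that (i) fails. List the irreducible curves in $\cC_{\kb}$ that
dominate $S$. For each $n$ there is then a point $s_n$ with $h(s_n)\ge n$
whose fiber contains a set of $N$ points, of rank at most $r$, that avoids the
first $n$ curves. These sets define $\Sigma\subset C(\Omega)\setminus C(\Kb)$
with $N$ elements and fiber rank at most $r$.
Propositions~\ref{prop:scales} and \ref{prop:one} give $\log N=O(b(\rho))$.
This is false if $c$ is large in terms of the pencil.

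Suppose that (ii) fails. We obtain $\Sigma\subset C(\Omega)$ in the same way,
now from $L$-rational points. The part of $\Sigma$ outside $C(\Kb)$ is bounded
as before. The part $\Sigma'$ inside $C(\Kb)$ has scale $\sigma_0$, so its
rank is at most $2r+1$ by Corollary~\ref{cor:rank}(i). The locus of
$(s,\Sigma')$ over $\kb$ is an irreducible curve with infinitely many
$L$-rational points. By Faltings's Theorem its geometric genus is at most $1$.
Proposition~\ref{prop:low} gives $\#\Sigma'\le r^{O(1)}$, and again
$\log N=O(b(\rho))$. None of the implied constants depends on $L$. \qed

\section{An example involving plane curves}\label{sec:ex}

Consider a fibration of a smooth projective surface with $\delta_0>0$ singular
fibers, each irreducible with one node. Let $\omega_{\mathrm{rel}}$ be its
relative dualizing sheaf and $\lambda$ the degree of its Hodge bundle, so that
$12\lambda=\omega_{\mathrm{rel}}^2+\delta_0$. Each reduction graph is a loop
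of length $1$ with one vertex. The formulas of \cite[\S4]{Zh2} give
\[
\varphi=\frac{g-1}{6g}\delta_0,\qquad
\omega^2=\omega_{\mathrm{rel}}^2-\frac{g-1}{3g}\delta_0.
\]
So \texttt{(H2)} is equivalent to
\[
\frac{\omega_{\mathrm{rel}}^2}{\delta_0}>\frac{g-1}{3g}+\frac g{3(2g+1)}.
\]
The right-hand side is less than $1/2$. Hence \texttt{(H2)} holds whenever the
slope $\omega_{\mathrm{rel}}^2/\lambda$ is at least $4$.

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
Let $G_0+sG_1=0$ be a Lefschetz pencil of plane curves of degree $n\ge5$. Its
total space is the plane blown up in $n^2$ points. Each singular member has
exactly one node and is therefore irreducible. We have
\[
\lambda=g=\tfrac12(n-1)(n-2),\qquad\delta_0=3(n-1)^2,\qquad
\omega_{\mathrm{rel}}^2=3(n-1)(n-3).
\]
So $\omega_{\mathrm{rel}}^2/\delta_0=(n-3)/(n-1)\ge1/2$, which gives
\texttt{(H2)}. The monodromy group is that of the family of all smooth plane
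curves of degree $n$. It has finite index in $\mathrm{Sp}_{2g}(\ZZ)$ by
\cite{Bea}, which gives \texttt{(H1)}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ax} J.~Ax, \emph{Some topics in differential algebraic geometry I},
Amer. J. Math. 94 (1972).
\bibitem{BKS} B.~Barak, P.~Kothari, D.~Steurer, \emph{Quantum entanglement,
sum of squares, and the log rank conjecture}, STOC 2017.
\bibitem{Bea} A.~Beauville, \emph{Le groupe de monodromie des familles
universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in
Math. 1194 (1986).
\bibitem{Bui} A.~Buium, \emph{Intersections in jet spaces and a conjecture of
S.~Lang}, Ann. of Math. 136 (1992).
\bibitem{CHM} L.~Caporaso, J.~Harris, B.~Mazur, \emph{Uniformity of rational
points}, J. Amer. Math. Soc. 10 (1997).
\bibitem{Dem} J.-P.~Demailly, \emph{Holomorphic Morse inequalities and the
Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. 7 (2011).
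\bibitem{Dil} G.~Dill, \emph{A generalized Vojta--R\'emond inequality}, Int.
J. Number Theory 16 (2020).
\bibitem{DGH1} V.~Dimitrov, Z.~Gao, P.~Habegger, \emph{Uniform bound for the
number of rational points on a pencil of curves}, Int. Math. Res. Not. (2021).
\bibitem{DGH2} V.~Dimitrov, Z.~Gao, P.~Habegger, \emph{Uniformity in
Mordell--Lang for curves}, Ann. of Math. 194 (2021).
\bibitem{EM} A.~El Alaoui, A.~Montanari, \emph{An information-theoretic view
of stochastic localization}, IEEE Trans. Inform. Theory 68 (2022).
\bibitem{Eld} R.~Eldan, \emph{Taming correlations through entropy-efficient
measure decompositions with applications to mean-field approximation}, Probab.
Theory Related Fields 176 (2020).
\bibitem{Fal} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche
Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
\bibitem{FL} J.~Freitag, O.~Le\'on S\'anchez, \emph{Effective uniform bounding
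in partial differential fields}, Adv. Math. 288 (2016).
\bibitem{Gao} Z.~Gao, \emph{Mixed Ax--Schanuel for the universal abelian
varieties and some applications}, Compos. Math. 156 (2020).
\bibitem{GV} T.~Gauthier, G.~Vigny, \emph{The geometric dynamical Northcott
and Bogomolov properties}, Ann. Sci. \'Ec. Norm. Sup\'er. 58 (2025).
\bibitem{Ge} T.~Ge, \emph{Intersecting subvarieties of abelian schemes with
group subschemes I}, preprint (2024).
\bibitem{Hab} P.~Habegger, \emph{Intersecting subvarieties of abelian
varieties with algebraic subgroups of complementary dimension}, Invent. Math.
176 (2009).
\bibitem{Hai} R.~Hain, \emph{Rational points of universal curves}, J. Amer.
Math. Soc. 24 (2011).
\bibitem{HP} E.~Hrushovski, A.~Pillay, \emph{Effective bounds for the number
of transcendental points on subvarieties of semi-abelian varieties}, Amer. J.
Math. 122 (2000).
\bibitem{Kuh} L.~K\"uhne, \emph{Equidistribution in families of abelian
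varieties and uniformity}, arXiv:2101.10272.
\bibitem{Rem} G.~R\'emond, \emph{In\'egalit\'e de Vojta g\'en\'eralis\'ee},
Bull. Soc. Math. France 133 (2005).
\bibitem{Sil} J.~Silverman, \emph{Heights and the specialization map for
families of abelian varieties}, J. Reine Angew. Math. 342 (1983).
\bibitem{Voj} P.~Vojta, \emph{Siegel's theorem in the compact case}, Ann. of
Math. 133 (1991).
\bibitem{YYZ} J.~Yu, X.~Yuan, S.~Zhou, \emph{Quantitativity on the number of
rational points in the Mordell conjecture}, arXiv:2602.01820.
\bibitem{YZ} X.~Yuan, S.~Zhang, \emph{Adelic line bundles on quasi-projective
varieties}, arXiv:2105.13587.
\bibitem{Zh1} S.~Zhang, \emph{Admissible pairing on a curve}, Invent. Math.
112 (1993).
\bibitem{Zh2} S.~Zhang, \emph{Gross--Schoen cycles and dualising sheaves},
Invent. Math. 179 (2010).
\bibitem{Zuc} S.~Zucker, \emph{Hodge theory with degenerating coefficients},
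Ann. of Math. 109 (1979).
\end{thebibliography}
\end{document}
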